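\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=3cm]{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=0mm}
\setlist[itemize]{noitemsep}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{question}{Question}

\newcommand{\rc}{\mathrm{RC}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\NM}{\mathsf{NM}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
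\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bK}{\mathbb K}
\newcommand{\bH}{\mathbb H}
\newcommand{\bV}{\mathbb V}
\newcommand{\rest}{{\restriction}}

\begin{document}
\title{Rado's Conjecture below a Woodin Limit of Woodin Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known consistency proofs of Rado's Conjecture start from at least a strongly compact cardinal. We show that the conjecture holds in a countably closed forcing extension of a model of determinacy. Its consistency strength is therefore strictly below that of a Woodin limit of Woodin cardinals.
\end{abstract}

\section{Introduction}

\emph{Rado's Conjecture} ($\rc$) is a compactness principle for the chromatic number of interval graphs \cite{Rado}. It refutes Martin's Axiom at $\omega_1$, yet it affects the whole universe much as Martin's Maximum does. It implies the Singular Cardinal Hypothesis and the failure of $\square_\kappa$ at every uncountable $\kappa$ \cite{Tod93}, and it makes every stationary set preserving forcing semiproper \cite{Doebler}. We use its equivalent formulation for trees.

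\begin{definition}[Todor\v{c}evi\'c \cite{Tod83}]
A tree is \emph{special} if it has a map into $\omega$ that is injective on chains. $\rc$ states that every non-special tree of height $\omega_1$ has a non-special subtree of size $\aleph_1$.
\end{definition}

\begin{theorem}[Todor\v{c}evi\'c \cite{Tod83}]
If $\kappa$ is supercompact, then $\Col(\omega_1,{<}\kappa)$ forces $\rc$.
\end{theorem}

A strongly compact cardinal suffices (see \cite{Zhang}), and this has remained the best upper bound. Eskew and Mohammadpour \cite{EM} recently obtained the analogue of $\rc$ at all regular cardinals from a proper class of supercompact cardinals. These proofs all lift an embedding witnessing strong compactness or supercompactness.

The known lower bounds come from failures of square. Blue, Larson and Sargsyan \cite{BLS2} showed that the failure of square everywhere is weaker than a Woodin limit of Woodin cardinals. They point to $\rc$ as an apparently strong principle for which no better lower bound is known. This leaves the following basic problem.

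\begin{question}
Does Rado's Conjecture have the consistency strength of a strongly compact cardinal?
\end{question}

We answer it negatively by forcing over the \emph{Nairian models} of \cite{BLS1,BLS2}. Let $\NM$ be the theory $\ZF+\mathsf{AD}_{\mathbb R}+{}$``$\Theta$ is regular''${}+V=L(\mathcal P(\mathbb R))+{}$Hod Pair Capturing${}+{}$``there is a minimal Nairian model''. By a theorem of Sargsyan, $\NM$ is consistent relative to a Woodin limit of Woodin cardinals; see the introductions of \cite{BLS1,BLS2,MS}.

\begin{mainthm}
Assume $\NM$, and let $N$ be a minimal Nairian model. Then $N$ has a countably closed class forcing extension satisfying $\ZFC+\mathsf{CH}+\rc$. Consequently, $\ZFC+\rc$ is consistent relative to a Woodin limit of Woodin cardinals, and has strictly smaller consistency strength.
\end{mainthm}

The closest earlier results obtain Martin's Maximum for posets of size continuum together with the global failure of square \cite{BLS2}, and the Strong Reflection Principle for $\omega_3$ (Blue, Sargsyan and Trang, as reported in \cite{MS}). The additional difficulty with $\rc$ is that non-specialness is a second-order property of trees of arbitrary size. An elementary submodel may believe that a small tree is non-special while a specializing function exists outside it.

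We overcome this by replacing non-specialness with a witness that remains valid when passed to a countably closed submodel. The witness comes from a uniformization theorem: in $N$, for arbitrarily large sets $X$, every relation between $X^\omega$ and the reals has a continuous uniformization on a comeager set. That theorem rests on the fact that $N$ can recognize the ranges of iteration maps into $\HOD$, although it does not contain the iteration strategies that produce them.

Section~\ref{sec:basics} collects the results we quote. Section~\ref{sec:hulls} proves the recognition theorem, and Section~\ref{sec:unif} derives uniformization from it. Section~\ref{sec:rc}, which uses no inner model theory, proves the Main Theorem.

\section{Basics}\label{sec:basics}

Stronger conditions are smaller. A forcing is $\mu$-closed if descending sequences of length less than $\mu$ have lower bounds, and $\sigma$-closed means $\omega_1$-closed. A set is an \emph{image} of $X$ if $X$ maps onto it, and $\Theta(X)$ is the least nonzero ordinal that is not an image of $X$.

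The basic open subsets of $X^\omega$ are the sets $[c]=\{x:c\subseteq x\}$ for $c\in X^{<\omega}$. A set is \emph{comeager} if it contains the intersection of an $\omega$-sequence of dense open sets. Under $\DC$, comeager sets are dense.

\begin{lemma}[Todor\v{c}evi\'c \cite{Tod83,Tod85}]\label{lem:tod}
Let $T$ be a tree of height at most $\omega_1$.
\begin{enumerate}
\item ($\ZFC$) If some regressive map on the non-minimal nodes of $T$ has special fibers, then $T$ is special.
\item ($\ZF$) If $T$ is non-special, it remains so after any well-orderable $\sigma$-closed forcing.
\end{enumerate}
\end{lemma}

The usual proof of (2) picks, by recursion on $t$, a condition deciding the color of $t$ below the conditions picked for its predecessors. It needs only a well-ordering of the forcing.

\begin{lemma}[McAloon]\label{lem:mcaloon}
($\ZF+\DC$) Suppose $|\mathbb R|=\aleph_1$ and $\bQ$ is $\sigma$-closed of size at most $\aleph_1$. Then $\bQ\times\Col(\omega_1,\omega_1)$ is forcing equivalent to $\Col(\omega_1,\omega_1)$.
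\end{lemma}

This follows from the $\ZFC$ version, applied in $L[A]$ for a set $A\subseteq\omega_1$ coding $\bQ$ and the reals.

\subsection*{The Nairian model}

From now on assume $\NM$. Fix a minimal Nairian model $N$ of height $\Omega<\Theta$. We use the term as in \cite[Definition 1.1]{BLS2}, including the requirement from \cite{BLS1,MS} that $\Omega$ is a limit of Woodin cardinals of $\HOD$. We need only the following properties. The first two come from the definition, and the third is from \cite[Theorem 1.3]{BLS2}.

\begin{fact}\label{fact:N}
\leavevmode
\begin{enumerate}
\item $N=L_\Omega(\HOD,\bigcup_{\alpha<\Omega}\alpha^\omega)$, where $\HOD$ enters as a predicate, and $N\models\ZF$.
\item In $\HOD$, $\Omega$ is an inaccessible limit of Woodin cardinals and of ${<}\Omega$-strong cardinals. No smaller inaccessible is a limit of ${<}\Omega$-strong cardinals.
\item Let $\langle\kappa_\alpha:\alpha<\Omega\rangle$ enumerate the ${<}\Omega$-strong cardinals of $\HOD$ and their limits, and put $\kappa_{-1}=\omega$. In $N$, for all $\alpha\geq-1$, we have $\kappa_{\alpha+1}=\Theta(\kappa_\alpha^\omega)$, and no $\nu^\omega$ with $\nu<\kappa_{\alpha+1}$ maps cofinally into $\kappa_{\alpha+1}$.
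\end{enumerate}
\end{fact}

In $N$, every nonempty set is an image of some $\gamma^\omega$. Since $V\models\DC$, it follows that $N\models\DC$.

Call an ordinal $\xi\in(\omega,\Omega)$ \emph{accessible} if $N$ has a cofinal map from $\nu^\omega$ into $\xi$ for some $\nu<\xi$, and let $\nu_\xi$ be the least such $\nu$. For limit $\alpha$, the cardinal $\kappa_\alpha$ is singular in $\HOD$. So by Fact~\ref{fact:N},
\begin{equation}\label{eq:dich}
\text{every $\xi\in(\omega,\Omega)$ is accessible or has the form $\kappa_{\alpha+1}$ with $\alpha\geq-1$.}
\end{equation}

\subsection*{Hod pairs}

A \emph{pair} is a least branch hod pair in the sense of \cite{Steel} whose premouse is a countable model of $\ZFC^-$. We usually omit the strategy from the notation. An \emph{iterate} is a countable non-dropping iterate with its tail strategy. An \emph{embedding} $j:(Q,\Lambda)\to(R,\Psi)$ is an elementary map such that $\Lambda$ is the pullback $\Psi^j$.

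\begin{fact}[Steel {\cite[Chapters 9 and 11]{Steel}}; see also \cite{JSS}]\label{fact:hod}
\leavevmode
\begin{enumerate}
\item The pullback of a pair under an elementary map is a pair. Iteration maps are embeddings, as are the maps obtained by copying an iteration along an embedding.
\item (Comparison and Dodd--Jensen.) The iterates of a pair $Q$ form a directed system with well-founded limit. We write $\pi_Q$ for the limit map. If there are embeddings $P\to Q\to R$ and $R$ is an iterate of $P$, then $P$ and $Q$ have a common iterate. An iteration map $Q\to R$ is pointwise least on the ordinals among all embeddings $Q\to R$.
\item (Generic interpretability.) If $\lambda$ is a limit of Woodin cardinals of $Q$, there is a term $\tau\in Q$ with the following property. Whenever $i:Q\to R$ is an iteration map and $g$ is $R$-generic for a collapse of size less than $i(\lambda)$, the term $i(\tau)$ gives the restrictions to $\mathrm{HC}^{R[g]}$ of the strategies of the $R|\eta$, for $\eta<i(\lambda)$.
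\item If $\delta$ is a successor cardinal and a cutpoint of $Q$, then the direct limit of $Q|\delta$ is $\pi_Q(Q|\delta)$, and its limit map is the restriction of $\pi_Q$.
\item $V_\Theta^{\HOD}$ is the universe of a premouse that is a union of such direct limits. The members $\theta_\beta$ of the Solovay sequence are cutpoints, and the successor members are non-measurable Woodin cardinals.
\end{enumerate}
\end{fact}

We also use Woodin's genericity iterations \cite{Outline}. If $\eta$ is Woodin in $Q$, $\gamma<\eta$, and $x$ is a real, then there is an iteration $i:Q\to R$, based on the interval $(\gamma,\eta)$, such that $x$ lies in a $\Col(\omega,i(\eta))$-extension of $R$.

Choose a successor ordinal $\beta$ with $\theta_\beta>\Omega$, and put
\[
\delta=\theta_\beta^+,\qquad \cH=\HOD|\theta_{\beta+\omega}^+.
\]
Here and until Section~\ref{sec:rc}, cardinal successors and regularity are computed in $\HOD$. By Fact~\ref{fact:hod}, $\cH$ is the direct limit of a pair $P$, and it has infinitely many Woodin cardinals above the cutpoint $\delta$. Every ordinal definable subset of $\cH|\Omega$ belongs to $\cH$, and $\cH|\Omega\subseteq N$.

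\subsection*{Codes}

A \emph{sequence} will mean a function $s:\omega\to\cH|\gamma$ for some $\gamma<\Omega$. All sequences belong to $N$. We freely merge countably many sequences with a common bound into one.

Let $\langle\varphi_n:n<\omega\rangle$ list the formulas. If $s(0)=n<\omega$, $s(1)=\theta$ is an ordinal, and $s^-=\langle s(2),s(3),\dots\rangle\in V_\theta^N$, put
\[
A_s=\{x\in V_\theta^N:V_\theta^N\models\varphi_n(x,s^-)\}.
\]
Otherwise put $A_s=\emptyset$. We call $s$ a \emph{code} for $A_s$. By the construction of $N$, each of its elements has a code. A set is \emph{$\cH$-definable} if it has a code belonging to $\cH$, or equivalently if it is definable in $N$ from an element of $\cH|\Omega$. We use two observations.
\begin{enumerate}[label=(C\arabic*)]
\item A set definable in $V^N_{\gamma+\omega}$ from finitely many sequences into $\cH|\gamma$ has a code that uses only the values of these sequences, natural numbers, and $\gamma+\omega$.
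\item If $Z$ is $\cH$-definable, then the least codes of its $\cH$-definable subsets are bounded in $\cH|\Omega$.
\end{enumerate}
For (C2), these codes form a set in $\HOD$. If it were unbounded, it would have size $\Omega$. Its initial segments would then inject every ordinal of $N$ into $\mathcal P(Z)$ inside $N$, contradicting Hartogs' theorem.

\section{Honest hulls}\label{sec:hulls}

Let $h_0=\ran\pi_P$. A \emph{hull} is a countable $h\prec\cH$ with $h_0\subseteq h$. Let $k_h:Q_h\to\cH$ invert its transitive collapse. Choose an iterate $S$ of $P$ with $h\subseteq\ran\pi_S$, and make $Q_h$ a pair by pulling back along $\pi_S^{-1}\circ k_h$. By Fact~\ref{fact:hod}, the resulting strategy does not depend on $S$, and $Q_h$ has a common iterate with $P$. Thus $\pi_{Q_h}$ also maps into $\cH$.

\begin{definition}
For a hull $h$, let $d_h=\pi_{Q_h}\circ k_h^{-1}:h\to\cH$. We call $h$ \emph{honest} if $d_h$ is the identity.
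\end{definition}

The word is borrowed from the generic codes of Kechris and Woodin \cite{KW}. Ranges of direct limit maps play related roles in Neeman's supercompactness measures \cite{Neeman} and in Sargsyan's condensing sets \cite{Sargsyan}.

Replacing $P$ by an iterate enlarges $h_0$ and discards some hulls, but does not change $Q_h$ or $d_h$ for the others. We may therefore \emph{enlarge $h_0$} to include any given countable subset of $\cH$ without disturbing what has already been proved. To begin with, assume $\Omega$, $\delta$ and the predicate used to build $N$ are in $h_0$. Since $\cH$ has a definable well-ordering, the elementary maps $d_h$ are determined by their action on ordinals.

\begin{lemma}\label{lem:hulls}
Let $h$ be a hull.
\begin{enumerate}
\item If $h'\supseteq h$ is a hull and $\xi\in h$, then $d_h(\xi)\leq d_{h'}(\xi)\leq\xi$. In particular, every $d_h$ fixes $h_0$ pointwise.
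\item If $h'\supseteq h$ is a hull, then $h^*=d_{h'}[h]$ is a hull and $d_{h^*}\circ d_{h'}\rest h=d_h$. In particular, $d_h[h]$ is honest.
\item If $R$ is an iterate of $Q_h$, there is a hull $h'\supseteq h$ such that $Q_{h'}=R$ as pairs and $k_{h'}^{-1}\circ k_h$ is the iteration map. Thus $d_{h'}\rest h=d_h$, and we can arrange that $\ran d_{h'}$ covers any given countable subset of $\cH$.
\item Every countable subset of $\cH$ is contained in an honest hull. A hull generated by a union of honest hulls is honest.
\end{enumerate}
\end{lemma}
\begin{proof}
If $j:Q\to R$ is an embedding between pairs with a common iterate, then Dodd--Jensen gives $\pi_Q\leq\pi_R\circ j$ on ordinals. Apply this to the embeddings $Q_h\to Q_{h'}\to S$, where $h'\subseteq\ran\pi_S$. This proves the inequalities in (1), and $d_{h_0}$ is the identity.

For (2), $k_{h^*}$ is the composition of the embedding $Q_h\to Q_{h'}$ with $\pi_{Q_{h'}}$. Since iteration maps are embeddings, $Q_{h^*}=Q_h$ as pairs.

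For (3), copy the iteration along $Q_h\to S$. This gives an iterate $S'$ of $S$ and an embedding $j:R\to S'$. Take $h'=\ran(\pi_{S'}\circ j)$.

For (4), the hulls $\ran\pi_S$ are honest, and the second assertion follows from (1).
\end{proof}

Write $h|\gamma=h\cap(\cH|\gamma)$. For countable $\sigma,e\subseteq\cH$, put
\[
\sigma[e]=\{f(a):f\in\sigma\text{ is a function and }a\in e^{<\omega}\cap\dom f\}.
\]
If $e$ is a sequence, we use its range here. If $\gamma\in h$ and $e\subseteq\cH|\gamma$, then $h[e]$ is the hull generated by $h\cup e$. Truncating the functions $f$ shows that
\begin{equation}\label{eq:trace}
h[e]|\gamma'=(h|\gamma')[e]\quad\text{whenever $\gamma'\in h$ is regular and $\gamma'>\gamma$.}
\end{equation}

Our aim is to compute $d_h(\xi)$ inside $N$ from a bounded part of $h$. We first compute the \emph{theory} of $d_h\circ s$. The next lemma is the standard derived model argument from the analysis of $\HOD$; compare \cite{SW}. Parameters from $h_0$ are interpreted in a pair $R$ through $\pi_R^{-1}$.

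\begin{lemma}\label{lem:capture}
For every formula $\varphi$ there is a formula $\varphi^*$, with parameters in $h_0$, such that the following holds. Let $h$ be a hull, $R$ an iterate of $Q_h$, and $g$ generic over $R$ for a poset in $R|\Omega^R$. If $s\in R[g]$ is a bounded $\omega$-sequence from $R|\Omega^R$, then
\[
N\models\varphi(\pi_R\circ s)\iff R[g]\models\varphi^*(s).
\]
\end{lemma}
\begin{proof}
Let $\lambda$ be the supremum of the Woodin cardinals of $P$, and let $\tau$ be its term from Fact~\ref{fact:hod}(3). The image of $\tau$ in $Q_h$ works for $Q_h$. Indeed, in a common iterate of $P$ and $Q_h$ it is forced to agree with the image of the term of $Q_h$, and this statement pulls back.

In $V^{\Col(\omega,\mathbb R)}$, perform successive genericity iterations of $R$ above $\delta^R$. They yield a well-founded limit $R_\omega$ such that $\mathbb R^V$ is the set of reals of a symmetric collapse of $R_\omega[g]$ below the image of $\lambda$. The iteration lifts to $R[g]$ and fixes $R|\delta^R$, its strategy, and $s$.

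In the symmetric extension, the image of $\tau$ defines this strategy on all of $\mathrm{HC}^V$. By Fact~\ref{fact:hod}(4), the extension therefore defines $\cH|\delta$ and $\pi_R\rest(R|\delta^R)$. Every $\omega$-sequence from $\cH|\delta$ in $V$ factors through a countable iterate, so the extension also defines $N$. These definitions are uniform in $R$.

Let $\varphi^*(s)$ say that the symmetric collapse forces $N\models\varphi(\pi_R\circ s)$, with $N$ and $\pi_R$ so defined. Homogeneity of the collapse and elementarity of $R[g]\to R_\omega[g]$ give the equivalence.
\end{proof}

For $\gamma<\Omega$, let $\eta_0<\eta_1$ be the first two Woodin cardinals of $\cH$ above $\gamma$, and put $w(\gamma)=\eta_1^{+++}$. We write $\mathrm p[S]$ for the projection of a tree of finite sequences.

\begin{lemma}\label{lem:trees}
For every formula $\varphi$ there is a family $\langle S_\gamma:\gamma<\Omega\rangle\in\cH$ of trees in $\cH|\Omega$ with the following property. If $h$ is a hull, $\gamma\in h\cap\Omega$, $s\in(h|\gamma)^\omega$, and $y$ enumerates $h|w(\gamma)$, then
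\[
N\models\varphi(d_h\circ s)\iff(s,y)\in\mathrm p[S_\gamma].
\]
\end{lemma}
\begin{proof}
In $\cH$, let $\dot U$ be the canonical $\Col(\omega,\eta_0)$-name for the set of $\omega$-sequences from $\cH|\gamma$ that satisfy $\varphi^*$. Let $\dot I$ be the canonical $\Col(\omega,\eta_1)$-name for the set of countable iteration trees on $\cH|\eta_0^{++}$ that follow $\pi_P(\tau)$. Using nice names, we have $\dot U\in\cH|\eta_0^{++}$ and $\dot I\in\cH|\eta_1^{++}$. Both belong to $h$.

For $e\in(\cH|\eta_1^{++})^\omega$, let $\bar Q$ be the transitive collapse of $h[e]|\eta_1^{++}$, and denote collapsed objects by bars. Consider the following conditions on $e$.
\begin{enumerate}[label=(\roman*)]
\item $h[e]|\eta_0^{++}=h|\eta_0^{++}$.
\item For some $\bar Q$-generic $g_1$, the interpretation of $\bar{\dot I}$ by $g_1$ contains a tree $\cT$ based on $(\bar\gamma,\bar\eta_0)$, with last model $R$ and iteration map $i$, such that $\bar s\in i(\bar{\dot U})^{g_0}$ for some $R$-generic $g_0$.
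\end{enumerate}
We claim that such an $e$ exists if and only if $N\models\varphi(d_h\circ s)$.

Suppose $e$ exists. By (i), the embedding $Q_h\to Q_{h[e]}$ is the identity on $Q_h|\bar\eta_0^{++}$, so the two pairs have the same strategy for this segment. Thus $\cT$ can be regarded as an iteration of $Q_h$ by its strategy, with last model $R^+$ extending $R$. Since $\cT$ is above $\bar\gamma$, we have $\pi_{R^+}\circ\bar s=d_h\circ s$. Lemma~\ref{lem:capture} gives $N\models\varphi(d_h\circ s)$.

Conversely, suppose $N\models\varphi(d_h\circ s)$. Take an iteration $\cT$ of $Q_h$, based on $(\bar\gamma,\bar\eta_0)$, that makes $\bar s$ generic. By Lemma~\ref{lem:capture}, it has the last property in (ii). Take another iteration of $Q_h$, based on $(\bar\eta_0^{++},\bar\eta_1)$, that makes a real coding $\cT$ generic. Realize its last model as a hull $h'\supseteq h$ by Lemma~\ref{lem:hulls}(3). Any enumeration $e$ of $h'|\eta_1^{++}$ satisfies (i) and (ii). This proves the claim.

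By \eqref{eq:trace}, conditions (i) and (ii) form a fixed $\Sigma^1_1$ property of the real coding the theory of
\[
(\cH|w(\gamma),\gamma,\dot U,\dot I,s(n),y(n),e(n))_{n<\omega}.
\]
Each digit of this real depends on finitely many coordinates of $(s,y,e)$, by a rule belonging to $\cH$. Let $S_\gamma$ be the tree of finite approximations to $s$, $y$, $e$ and a witness to the $\Sigma^1_1$ property.
\end{proof}

For a countable $\sigma\subseteq\cH|w(\gamma)$, say that \emph{$\sigma$ predicts $\varphi(s)$ at $\gamma$} if $(s,y)\in\mathrm p[S_\gamma]$ for some enumeration $y$ of $\sigma$. For fixed $\varphi$ and $\gamma$, this is an $\cH$-definable relation in $N$.

\begin{theorem}\label{thm:local}
There are an ordinal definable $\ell:\Omega\to\Omega$ and functions $\langle D_\xi:\xi<\Omega\rangle$, with every proper initial segment $\cH$-definable, such that after enlarging $h_0$,
\[
d_h(\xi)=D_\xi(h|\ell(\xi))\quad\text{for every hull $h$ and every $\xi\in h\cap\Omega$.}
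\]
\end{theorem}
\begin{proof}
By recursion, choose the least regular cardinals $\ell_0(\xi)<\ell_1(\xi)<\ell_2(\xi)<\ell(\xi)$ with the following properties.
\begin{itemize}
\item $\ell_0(\xi)$ exceeds $\xi$ and every $\ell(\zeta)$ with $\zeta<\xi$. If $\xi$ is accessible, some sequence into $\cH|\ell_0(\xi)$ codes a cofinal map from $\nu_\xi^\omega$ into $\xi$.
\item $\ell_1(\xi)=w(\ell_0(\xi))$.
\item Every $\cH$-definable family of countable subsets of $\cH|\ell_1(\xi)$ has a code in $\cH|\ell_2(\xi)$.
\item $\ell(\xi)=w(\ell_2(\xi))$.
\end{itemize}
They exist below $\Omega$ by (C2) and the regularity of $\Omega$ in $\HOD$.

Together with $D_\xi$ we define a family $K_\xi$ of countable subsets of $\cH|\ell_1(\xi)$. Membership in $K_\xi$ will guarantee that $\xi$ is not moved. Suppose $D_\zeta$ and $K_\zeta$ are defined for $\zeta<\xi$, and abbreviate $D_\zeta(\sigma|\ell(\zeta))$ by $D^\sigma(\zeta)$. Put $\sigma\in K_\xi$ if both of the following hold, with predictions made at $\ell_0(\xi)$.
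\begin{enumerate}[label=(\alph*)]
\item $D^\sigma(\zeta)=\zeta$ for all $\zeta\in\sigma\cap\xi$.
\item If $\xi$ is accessible and $\nu=\nu_\xi$, then there is $s\in(\sigma|\ell_0(\xi))^\omega$ such that:
\begin{itemize}
\item $A_s$ is a cofinal map from $\nu^\omega$ into $\xi$, and $\sigma$ predicts this statement about $(s,\nu,\xi)$;
\item whenever $e\in(\cH|\ell_0(\xi))^\omega$, $x\in(\sigma[e]\cap\nu)^\omega$, $\zeta\in\sigma[e]\cap\xi$, and $\sigma[e]$ predicts $A_s(x)=\zeta$, we have $A_s(D^{\sigma[e]}\circ x)=D^{\sigma[e]}(\zeta)$.
\end{itemize}
\end{enumerate}
Let $c(\xi)\in\cH|\ell_2(\xi)$ be the least code for $K_\xi$ in $\cH$.

Now let $\sigma\subseteq\cH|\ell(\xi)$ be countable. Call $e\in(\cH|\ell_0(\xi))^\omega$ \emph{allowed for $\sigma$} if, for some enumeration $y$ of $\sigma|\ell_1(\xi)$, the set $\sigma[e]$ predicts at $\ell_2(\xi)$ the statement $\ran y\in A_{c(\xi)}$ about $(y,c(\xi))$. Define
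\[
D_\xi(\sigma)=\sup\{D^{\sigma[e]}(\zeta)+1:e\text{ is allowed for }\sigma\text{ and }\zeta\in\sigma[e]\cap\xi\}.
\]

This recursion does not mention hulls, and it uses predictions for only three formulas. Each proper initial segment can be carried out in $N$ from a parameter in $\cH|\Omega$. So these segments are $\cH$-definable, which also justifies the choice of $c(\xi)$. The functions $c,\ell_0,\ell_1,\ell_2,\ell$ and $\xi\mapsto\nu_\xi$ are ordinal definable. Enlarge $h_0$ to contain them.

We prove by induction on $\xi$ that for every hull $h$ containing $\xi$:
\begin{enumerate}[label=(\Roman*)]
\item if $h$ is honest, then $h|\ell_1(\xi)\in K_\xi$;
\item if $h|\ell_1(\xi)\in K_\xi$, then $d_h(\xi)=\xi$;
\item $D_\xi(h|\ell(\xi))=d_h(\xi)$.
\end{enumerate}
We first note a consequence of (III) below $\xi$.
\begin{itemize}
\item[$(*)$] For every countable $a\subseteq d_h(\xi)$ there is $e\in(\cH|\ell_0(\xi))^\omega$ such that $d_{h[e]}\rest h=d_h$ and $a\subseteq d_{h[e]}[h[e]\cap\xi]$.
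\end{itemize}
Indeed, take $h'\supseteq h$ as in Lemma~\ref{lem:hulls}(3) with $a\subseteq\ran d_{h'}$, and let $e$ enumerate $h'|\ell_0(\xi)$. Then $h\subseteq h[e]\subseteq h'$, so $d_{h[e]}\rest h=d_h$ by Lemma~\ref{lem:hulls}(1). By induction, $d_{h[e]}$ and $d_{h'}$ agree below $\xi$.

\emph{Proof of} (I). Clause (a) holds by induction. Suppose $\xi$ is accessible. Let $\psi(y,\nu,\xi)$ say that some sequence into $\ran y$ codes a cofinal map from $\nu^\omega$ into $\xi$. There is an honest $h'\supseteq h$ such that $\psi(y,\nu_\xi,\xi)$ holds for every enumeration $y$ of $h'|\ell_0(\xi)$. By Lemma~\ref{lem:capture}, over $Q_{h'}$ it is forced that a generic enumeration of the collapse of this set satisfies $\psi^*$. By elementarity the same is true over $Q_h$. Since $h$ is honest, the lemma now gives $s\in(h|\ell_0(\xi))^\omega$ coding such a map.

Every $d_{h[e]}$ fixes $h$ pointwise, and so fixes $s$, $\nu_\xi$ and $\xi$. Hence $s$ witnesses (b), by Lemma~\ref{lem:trees} and induction.

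\emph{Proof of} (II). By (a) and induction, $d_h$ fixes $h\cap\xi$ pointwise. If $\xi$ is not accessible, then by \eqref{eq:dich} it is definable in $\cH$ from $\Omega$ and members of $h\cap\xi$. So it is fixed too.

Otherwise let $s$ witness (b), and put $s'=d_h\circ s$ and $\nu=\nu_\xi$. By the prediction in (b), $A_{s'}$ maps $\nu^\omega$ into $d_h(\xi)$. Take any $x'\in\nu^\omega$, and let $\zeta'=A_{s'}(x')$. By $(*)$ there are $e$, $x\in(h[e]\cap\nu)^\omega$ and $\zeta\in h[e]\cap\xi$ such that $d_{h[e]}$ extends $d_h$ and takes $(x,\zeta)$ to $(x',\zeta')$. Then $h[e]|\ell_1(\xi)$ predicts $A_s(x)=\zeta$. By (b) and induction, $A_s(x')=\zeta'<d_h(\xi)$. As $A_s$ is cofinal in $\xi$ and $x'$ was arbitrary, $d_h(\xi)=\xi$.

\emph{Proof of} (III). Fix $e\in(\cH|\ell_0(\xi))^\omega$. Put $h^*=d_{h[e]}[h]$ and $\xi^*=d_{h[e]}(\xi)\leq\xi$. Since $d_{h[e]}$ fixes $c$ and $\ell_1$, Lemma~\ref{lem:trees} gives
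\[
e\text{ is allowed for }h|\ell(\xi)\iff h^*|\ell_1(\xi^*)\in K_{\xi^*}.
\]
If $e$ is allowed, then (II) at $\xi^*$ and Lemma~\ref{lem:hulls}(2) give $\xi^*=d_{h^*}(\xi^*)=d_h(\xi)$. Thus $d_{h[e]}(\zeta)<d_h(\xi)$ for every $\zeta\in h[e]\cap\xi$. By induction, $D_\xi(h|\ell(\xi))\leq d_h(\xi)$.

Conversely, given $\zeta'<d_h(\xi)$, take $e$ as in $(*)$ for $\{\zeta'\}$. Then $h^*=d_h[h]$ is honest, so $e$ is allowed by (I) at $\xi^*$. Hence $\zeta'<D_\xi(h|\ell(\xi))$.
\end{proof}

Call a nonzero $\lambda<\Omega$ \emph{suitable} if it is closed under $\ell$ and every element of $V_\lambda^N$ has a code with values in $\cH|\lambda$. The suitable ordinals form an ordinal definable club in $\Omega$. If $\lambda$ is suitable, then in $N$ the set $V_\lambda$ is an image of $\lambda^\omega$.

\begin{corollary}\label{cor:C}
Let $\lambda$ be suitable.
\begin{enumerate}
\item An $\cH$-definable function computes $d_h\rest(h|\lambda)$ from $h|\lambda$, for every hull $h$.
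\item If $\lambda\in h_0$, then $C_\lambda=\{e\in\lambda^\omega:h_0[e]\text{ is honest}\}$ belongs to $N$. Every countable subset of $\lambda$ is covered by the range of a member of $C_\lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
The canonical well-ordering of $\cH|\lambda$ has type $\lambda$, so (1) follows from Theorem~\ref{thm:local}. The hull $h_0[e]$ is honest exactly when $d_{h_0[e]}$ fixes each $e(n)$. By (1) and \eqref{eq:trace}, $N$ can test this using the parameter $h_0|\lambda^+$. Finally, if $h$ is honest and $e$ enumerates $h\cap\lambda$, then $h_0[e]|\lambda=h|\lambda$, so $e\in C_\lambda$.
\end{proof}

\section{Uniformization and small submodels}\label{sec:unif}

Honest hulls let us make choices. We choose a leftmost sequence that is predicted to be a witness, and then apply $d$ to obtain an actual witness.

\begin{lemma}\label{lem:basis}
For every $\gamma<\Omega$ there are a regular $\gamma'\in(\gamma,\Omega)$ and an $\cH$-definable function $F_\gamma$ such that, after one enlargement of $h_0$, the following holds for all $\gamma$. If $h$ is honest, $\gamma\in h$, $s\in(h|\gamma)^\omega$, $y$ enumerates $h|\gamma'$, and $A_s\neq\emptyset$, then $F_\gamma(s,y)\in A_s$.
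\end{lemma}
\begin{proof}
By Collection in $N$, there is a least suitable $\beta>\gamma$ such that every nonempty $A_s$ with $s\in(\cH|\gamma)^\omega$ has an element coded by a sequence into $\cH|\beta$. Put $\gamma'=w(\beta)$, and enlarge $h_0$ to contain the map $\gamma\mapsto\beta$.

For $e\in(\cH|\beta)^\omega$, let $z_e(n)=e(2n)$. Let $E$ be the set of $e$ such that $h[e]|\gamma'$ predicts $A_{z_e}\in A_s$ at $\beta$. To see that $E$ is nonempty, take $z\in(\cH|\beta)^\omega$ with $A_z\in A_s$, and an honest $h'\supseteq h\cup\ran z$. Let $e$ enumerate $h'|\beta$ with $z_e=z$. By Corollary~\ref{cor:C}(1), $d_{h[e]}$ fixes $z$ and $s$, so $e\in E$.

By \eqref{eq:trace}, $y$ and $e$ give a canonical enumeration of $h[e]|\gamma'$ that depends continuously on $e$. By Lemma~\ref{lem:trees}, $E$ is therefore the projection of a tree on a well-ordered set, defined uniformly from $s$ and $y$. Let $e$ come from its leftmost branch, and put
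\[
F_\gamma(s,y)=A_{d_{h[e]}\circ z_e}.
\]
By Corollary~\ref{cor:C}(1), this is computed in $N$ from $s$, $y$ and a parameter in $\cH|\Omega$. Since $h$ is honest, $d_{h[e]}\circ s=s$. The prediction therefore says that $F_\gamma(s,y)\in A_s$.
\end{proof}

We also put into $h_0$ the map sending $\gamma$ to the least code of $F_\gamma$. The next proposition is a variant of the reflection principle in \cite[Theorem 1.3(10)]{BLS2}. We prove it because we need the filtration in its statement.

\begin{proposition}\label{prop:LS}
Let $\lambda$ be suitable and $X=\lambda^\omega$. The following holds in $N$. Suppose $\mu\leq\lambda$ is a limit ordinal, $\theta>\lambda$, $(V_\theta)^X\subseteq V_\theta$, and $a\in V_\theta$. Then there are $Y\prec V_\theta$ and $\langle f_\alpha:\alpha<\mu\rangle$ such that:
\begin{enumerate}
\item $V_\lambda\cup X\cup\{\lambda,a\}\subseteq Y$;
\item each $f_\alpha$ belongs to $Y$ and is a function with domain $X$;
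\item the ranges of the $f_\alpha$ increase, and their union is $Y$.
\end{enumerate}
In particular, $Y$ is an image of $X$. If $\mu=\omega_1$, then $Y^\omega\subseteq Y$.
\end{proposition}
\begin{proof}
Fix a code for $a$. In $\HOD$, choose increasing regular cardinals $\langle\gamma_\alpha:\alpha\leq\mu\rangle$ below $\Omega$ as follows. Take $\gamma_0>\theta$ so that $\cH|\gamma_0$ contains the values of that code. Take $\gamma_{\alpha+1}$ so that $\cH|\gamma_{\alpha+1}$ contains $\gamma_\alpha'$ and the least code of $F_{\gamma_\alpha}$. Enlarge $h_0$ to contain this sequence, $\lambda$, $\theta$, and the values of the code for $a$. For $\alpha<\mu$, put
\[
Y_\alpha=V_\theta^N\cap\{A_s:s\in(h_0[e]|\gamma_\alpha)^\omega\text{ for some }e\in X\},
\]
and let $Y=\bigcup_{\alpha<\mu}Y_\alpha$. Clause (1) is immediate.

List as $\langle u_n:n<\omega\rangle$ the functions in $h_0$ with domain $\lambda^{<\omega}$. For $\alpha\leq\mu$, put $t_\alpha(n)=u_n\cap(\cH|\gamma_\alpha)$. By regularity, $t_\alpha$ is a sequence into $\cH|\gamma_\alpha$. For $\alpha<\mu$, its values lie in $h_0[\{\alpha\}]$.

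For $e\in X$, the set $h_0[e]|\gamma_\alpha$ consists of the values of the $t_\alpha(n)$ at finite tuples from $e$. So $t_\alpha$ and $e$ give a canonical enumeration $y_{\alpha,e}$ of it. Identify $X$ with $X\times\omega^\omega$. Let $f_\alpha(e,r)=A_{y_{\alpha,e}\circ r}$ if this set is in $V_\theta^N$, and let $f_\alpha(e,r)=\emptyset$ otherwise. Then $\ran f_\alpha=Y_\alpha$. Since $f_\alpha$ is defined from $t_\alpha$, $\lambda$ and $\theta$, it belongs to $Y_{\alpha+1}$ by (C1). The whole sequence $\langle f_\alpha:\alpha<\mu\rangle$ is in $N$, being defined from $t_\mu$ and $\langle\gamma_\alpha:\alpha\leq\mu\rangle$.

For elementarity, let $B\neq\emptyset$ be definable over $V_\theta^N$ from members of $Y_\alpha$. Choose $e\in C_\lambda$ so that $h=h_0[e]$ contains $\alpha$ and these members have codes into $h|\gamma_\alpha$. By (C1), $B=A_s$ for some $s\in(h|\gamma_{\alpha+1})^\omega$. Let $y$ enumerate $h|\gamma_{\alpha+1}'$. Then $F_{\gamma_{\alpha+1}}(s,y)$ belongs to $B$. It is defined from sequences into $h|\gamma_{\alpha+2}$, so it belongs to $Y_{\alpha+3}$.

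Finally, if $\mu=\omega_1$, every $\omega$-sequence from $Y$ has the form $f_\alpha\circ u$ with $u\in X^\omega\subseteq Y$.
\end{proof}

\begin{proposition}\label{prop:unif}
Let $\lambda$ be suitable and $X=\lambda^\omega$. The following hold in $N$.
\begin{enumerate}
\item Every subset of $X^\omega$ agrees with an open set on a comeager set.
\item For every $R\subseteq X^\omega\times\mathcal P(\omega)$ there are a comeager $\cG\subseteq X^\omega$ and a continuous $F:\cG\to\mathcal P(\omega)$ such that $R(x,F(x))$ for all $x\in\cG\cap\dom R$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let the set be $A_s$, where $s\in Z=(\cH|\gamma)^\omega$. We use Woodin's direct limit of Vop\v{e}nka algebras (see \cite{SW}). Let $\bV$ consist of the nonempty $\cH$-definable subsets of the sets $Z\times X^n$, for $n<\omega$. Put $B\leq B'$ if $B$ has at least as many coordinates as $B'$ and projects into $B'$. Identifying conditions with their least codes, we have $\bV\in\cH|\Omega$ by (C2). Each $x\in X^\omega$ determines a filter
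\[
G_x=\{B\in\bV:(s,x\rest n)\in B\text{ for some }n\}.
\]
The conditions specifying single values of the coordinates give a name $\dot z\in\cH$ for the point $(s,x)$.

Suppose $D\in\cH$ is dense in $\bV$. Then
\[
D^*=\{c\in X^{<\omega}:(s,c)\text{ belongs to a member of }D\}
\]
is dense in $X^{<\omega}$. Indeed, project to $Z\times X^n$ all members of $D$ that have enough coordinates. The complement of the union is $\cH$-definable and has no extension in $D$, so it is empty.

Take a suitable $\lambda'>\lambda,\gamma$ with $\bV\in\cH|\lambda'$. Enlarge $h_0$ to contain $\lambda'$, $\bV$, $\dot z$ and the values of $s$. Let $a$ be a tuple consisting of $s$, $\lambda$, $\gamma$, $\bV$, $\cH|\lambda'$, $C_{\lambda'}$ and an enumeration of $h_0|\lambda'^+$. By Fact~\ref{fact:N}(3) and Proposition~\ref{prop:LS}, there are in $N$ a large $\theta$, a model $Y\prec V_\theta$ containing $X\cup\{a\}$, and a surjection $f:X\to Y$. For comeager many $x$:
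\begin{itemize}
\item $M=f[\ran x]$ is elementary in $Y$ and contains $a$ and every $x(n)$;
\item $x$ has an initial segment in each dense subset of $X^{<\omega}$ that belongs to $M$.
\end{itemize}
These are countably many dense requirements, indexed by formulas and positions in $x$.

Fix such an $x$, and let $h=h_0[M\cap\lambda']$. By the choice of $a$, we have $h|\lambda'=M\cap(\cH|\lambda')$. Each member of $M\cap\lambda'$ is a value of some $e\in C_{\lambda'}\cap M$, and $\ran e\subseteq M$. So $h$ is honest by Lemma~\ref{lem:hulls}(4).

If $D\in h$ is dense in $\bV$, then $D^*\in M$, so $G_x$ meets $D$. By elementarity it meets $D$ inside $M$, and hence inside $h$. Thus $G_x\cap h$ collapses to a $Q_h$-generic filter, and this filter interprets the collapse of $\dot z$ as the pointwise collapse of $(s,x)$.

Let $\varphi(s,x)$ say that $x\in A_s$. By honesty and Lemma~\ref{lem:capture}, $x\in A_s$ if and only if some member of $G_x\cap h$ forces $\varphi^*(\dot z)$ over $\cH$. Some member of $G_x\cap h$ decides this statement, so we may replace $G_x\cap h$ by $G_x$. The resulting condition on $x$ defines an open set in $N$.

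(2) Enlarge $h_0$ to contain $\lambda$, the values of a code for $R$, and a sufficiently large $\gamma$. Let $h_x=h_0[\bigcup_n\ran x(n)]$. For comeager many $x$, each $\ran x(n)$ is covered by the range of some $x(m)\in C_\lambda$, and then $h_x$ is honest.

From $x$ we can uniformly define in $N$ a code $s_x\in(h_x|\gamma)^\omega$ for the section $R_x$. Using \eqref{eq:trace} and a fixed enumeration of $h_0|\gamma'$, we can also define an enumeration $y_x$ of $h_x|\gamma'$. By Lemma~\ref{lem:basis}, $F(x)=F_\gamma(s_x,y_x)$ uniformizes $R$ at those $x\in\dom R$ that lie in the comeager set. Put $F(x)=\emptyset$ elsewhere. Now apply (1) and countable choice to the sets $\{x:n\in F(x)\}$ and their complements. This gives a comeager set on which $F$ is continuous.
\end{proof}

\section{Forcing Rado's Conjecture}\label{sec:rc}

We now take $N$ as the ground model. As usual, generic filters may be obtained by passing to a countable elementary submodel. The notation $V_\theta$ always refers to $N$.

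Call $\lambda$ \emph{good} if it is a limit ordinal above $\omega_1$, $V_\lambda$ is an image of $\lambda^\omega$, and $\lambda$ satisfies the conclusions of Propositions~\ref{prop:LS} and~\ref{prop:unif}. This is a first-order property in $N$. For every set $Z$ there are arbitrarily large good $\lambda$ with $(V_\lambda)^Z\subseteq V_\lambda$. Indeed, by Fact~\ref{fact:N}(3), the supremum of the first $\kappa_{\alpha+1}$ suitable ordinals works for all large $\alpha$.

Suppose $\dot T$ is a $\bP$-name for a tree of height $\omega_1$ on an ordinal $\rho$, and $\bP,\dot T\in Y\prec V_\theta$. A generic filter $\bar G\subseteq\bP\cap Y$ decides the order and the levels of the nodes in $\rho\cap Y$. So it determines a tree on $\rho\cap Y$, which we call $T_{\bar G}$.

\begin{lemma}\label{lem:reflect}
Let $\bP$ be $\sigma$-closed, let $\dot T$ be as above, and let $G\subseteq\bP$ be generic with $p_0\in G$. Suppose $\dot T^G$ is non-special in some outer model $W\models\ZFC$ of $N[G]$ that has no new $\omega$-sequences from $N$. Then there are $p_1\leq p_0$ and $a\in N$ with the following property in $N$. For all large $\theta$ and all $Y\prec V_\theta$ with $a\in Y$ and $Y^\omega\subseteq Y$, the condition $p_1$ forces in $\bP\cap Y$ that $T_{\bar G}$ is non-special.
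\end{lemma}
\begin{proof}
We may assume that no condition is an ordinal. Take a good $\lambda$ with $\bP,\dot T,\rho\in V_\lambda$. Let $X=\lambda^\omega$, and fix a surjection $v:X\to V_\lambda$. Associate a condition $p(c)$ to each $c\in X^{<\omega}$ as follows. Put $p(\emptyset)=p_0$. Put $p(c^\frown u)=v(u)$ if $v(u)$ is a condition below $p(c)$, and put $p(c^\frown u)=p(c)$ otherwise.

For $x\in X^\omega$ and $b\subseteq\omega$, let $R(x,b)$ hold if there are $q\in\bP$ and $t<\rho$ such that:
\begin{enumerate}[label=(\alph*)]
\item $q\leq p(x\rest n)$ for all $n$;
\item $q$ forces that the set of predecessors of $t$ is $\{v(x(n)):n\in b\}$;
\item $q\Vdash t\notin v(x(n))$ whenever $v(x(n))$ is a name for an antichain of $\dot T$.
\end{enumerate}

\emph{Step 1: $\dom R$ meets every comeager set.} Let $\langle E_n:n<\omega\rangle\in N$ list dense subsets of $X^{<\omega}$. Work in $W$, with $T=\dot T^G$. Expand a large $H_\chi$ by a well-ordering and constants for the objects at hand. For $t\in T$, let $M_t$ be the Skolem hull of the predecessors of $t$.

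Some $t$ belongs to no antichain in $M_t$. Otherwise, each non-minimal $t$ would have a predecessor $r(t)$ such that $t$ lies in an antichain in the Skolem hull of $\{s:s\leq_T r(t)\}$. The fibers of $r$ would be special, contradicting Lemma~\ref{lem:tod}(1).

Fix such a $t$. For each $c$ and $n$, the set $\{p(c'):c\subseteq c'\in E_n\}$ is dense below $p(c)$. By genericity and elementarity, we can therefore build $x\in(X\cap M_t)^\omega$ that meets every $E_n$, keeps every $p(x\rest n)$ in $G$, and lists all predecessors of $t$ among the $v(x(n))$. Let $b=\{n:v(x(n))<_Tt\}$. Both $x$ and $b$ are in $N$. Some condition of $G$ satisfies (b) and (c) and forces all $p(x\rest n)$ into the generic filter. By $\DC$ and $\sigma$-closure, it has an extension satisfying (a). So $R(x,b)$ holds.

\emph{Step 2: a witness to non-specialness.} Work in $N$. By Step 1 and Proposition~\ref{prop:unif}, there are $c_0\in X^{<\omega}$, a comeager $\cG$, and a continuous $F$ on $\cG$ such that $R(x,F(x))$ holds for all $x\in\cG\cap[c_0]$. For $c\supseteq c_0$, put
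\[
B(c)=\{v(c(n)):n<|c|\text{ and }n\in F(x)\text{ for all }x\in\cG\cap[c]\}.
\]
These finite sets of nodes increase with $c$. By continuity, their union along any $x\in\cG\cap[c_0]$ is $\{v(x(n)):n\in F(x)\}$. Define the name
\[
\dot J_c=\{(\check s,p(c')):c'\supseteq c\text{ and }s\in B(c')\}.
\]
Let $\dot L_c\in V_\lambda$ be the canonical name for the antichain of minimal elements of $\dot T\setminus\dot J_c$.

Fix a sequence $\langle E_n:n<\omega\rangle$ of dense subsets of $X^{<\omega}$ such that every $x\supseteq c_0$ meeting them all belongs to $\cG$ and lists each $\dot L_{x\rest m}$, for $m\geq|c_0|$, among the $v(x(n))$. We claim that for every such $x$ there are $q$ and $t$ such that, for all $m\geq|c_0|$:
\begin{enumerate}[label=(\roman*)]
\item $q\leq p(x\rest m)$;
\item $q\Vdash s<_{\dot T}t$ for every $s\in B(x\rest m)$;
\item for every $q'\leq q$ there is $c\supseteq x\rest m$ with $t\in B(c)$ and $p(c)\leq q'$.
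\end{enumerate}
Take $q$ and $t$ witnessing $R(x,F(x))$. Clauses (i) and (ii) are clear. The condition $q$ forces that all predecessors of $t$ lie in $\dot J_{x\rest m}$. By (c) it also forces $t\notin\dot L_{x\rest m}$. Hence it forces $t\in\dot J_{x\rest m}$. So each $q'\leq q$ is compatible with $p(c')$ for some $c'\supseteq x\rest m$ with $t\in B(c')$. Appending to $c'$ a $v$-preimage of a common extension gives (iii).

\emph{Step 3: passing to $Y$.} Let $p_1=p(c_0)$, and let $a$ be the tuple of the objects of $N$ fixed above. Let $Y$ be as in the statement. Suppose some $p_2\leq p_1$ forces in $\bP\cap Y$ that $\dot f$ specializes $T_{\bar G}$. The name $\dot f$ need not belong to $Y$.

Say that $c\in(X\cap Y)^{<\omega}$, with $c\supseteq c_0$, \emph{uses the color $n$} if there is $s\in B(c)$ such that $p(c)$ forces in $\bP\cap Y$ that $\dot f(s)=n$. By $\DC$, build $x\in(X\cap Y)^\omega$ that extends $c_0$, has an initial segment $c$ with $p(c)\leq p_2$, and meets every $E_n$. Arrange also that for each $n$, some initial segment $c^n\supseteq c_0$ of $x$ either uses $n$ or has no extension that uses $n$.

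Since $Y^\omega\subseteq Y$, we have $x\in Y$. So there are $q,t\in Y$ satisfying (i)--(iii). Choose $q'\leq q$ in $\bP\cap Y$ and $n$ such that $q'$ forces $\dot f(t)=n$. By (iii) and elementarity, some extension of $c^n$ in $Y$ uses $n$. Hence $c^n$ itself uses $n$, say at the node $s$. By (i) and (ii), $q'$ forces that $s$ is below $t$ and that $\dot f(s)=\dot f(t)$. This is a contradiction.
\end{proof}

We now define the extension. Fix a good $\lambda_*$, and put $X_*=\lambda_*^\omega$ and $\kappa=\Theta(X_*)$. Let $\bK$ consist of the countable partial functions from $\kappa\times\omega_1$ to $X_*$. Write $\bK\rest\alpha$ for the part with domain in $\alpha\times\omega_1$. The forcing $\bK$ is $\sigma$-closed, and its first coordinate makes $X_*$, and hence $\mathbb R$, of size $\aleph_1$. For $\alpha<\kappa$, the poset $\bK\rest\alpha$ is an image of $X_*$.

\begin{lemma}\label{lem:K}
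Let $K\subseteq\bK$ be generic. Let $Y\prec V_\theta$ be given by Proposition~\ref{prop:LS} for $\lambda_*$ and $\mu=\omega_1$, with $\bK\in Y$. Then $\alpha=Y\cap\kappa$ is an ordinal below $\kappa$, and $\bK\cap Y=\bK\rest\alpha$. In $N[K]$, the model $Y[K]\prec V_\theta[K]$ has size $\aleph_1$ and is closed under $\omega$-sequences.

Consequently, $N[K]\models\DC_{\omega_1}$, and every subset of $\omega_1$ in $N[K]$ belongs to $N[K\rest\beta]$ for some $\beta<\kappa$.
\end{lemma}
\begin{proof}
Every nonzero ordinal in $Y\cap\kappa$ is an image of $X_*\subseteq Y$ by a map in $Y$. So $Y\cap\kappa$ is an ordinal, and it is below $\kappa$ because $Y$ is an image of $X_*$. Countable closure gives $\bK\cap Y=\bK\rest\alpha$. Thus $K$ meets each dense set belonging to $Y$ inside $Y$, which gives $Y[K]\prec V_\theta[K]$.

In $N[K]$ the set $Y$ has size $\aleph_1$. So we can choose names in $Y$ for the terms of any $\omega$-sequence from $Y[K]$. The sequence of names is in $N$, and hence in $Y$.

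Any instance of $\DC_{\omega_1}$ belongs to such a model $Y[K]$, and a well-ordering of that model provides a solution. A subset of $\omega_1$ with a name in $Y$ is computed from $K\rest\alpha$.
\end{proof}

\begin{lemma}\label{lem:DC}
Let $G\subseteq\bP$ be generic, where $\bP\in N$. Suppose that in $N[G]$, $\mu$ is regular and uncountable and $\DC_{<\mu}$ holds. Let $\lambda$ be good, with $\bP,\mu\in V_\lambda$ and $(V_\lambda)^{\bP\times\mu}\subseteq V_\lambda$. Then $\bQ=\Col(\mu,V_\lambda)^{N[G]}$ forces $\DC_\mu$ over $N[G]$.
\end{lemma}
\begin{proof}
Conditions of $\bQ$ are sequences from $V_\lambda$ of length less than $\mu$. Each has a name given by a partial function from $\bP\times\mu$ to $V_\lambda$. So we may regard $\bP*\dot\bQ$ as a subset of $V_\lambda$.

Let $H\subseteq\bQ$ be generic. By $\DC_{<\mu}$, it adds no sequences of length less than $\mu$, and it makes $X=\lambda^\omega\subseteq V_\lambda$ of size $\mu$. Take $Y$ and $\langle f_\alpha:\alpha<\mu\rangle$ from Proposition~\ref{prop:LS}, with $Y$ containing the forcing and a name for a given instance of $\DC_\mu$. Since $V_\lambda\subseteq Y$, the model $Y[G*H]$ is elementary in $V_\theta[G*H]$. It has size $\mu$.

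Given a sequence from this model of length less than $\mu$, choose names in $Y$ for its terms. By regularity, the sequence of names is $f_\alpha\circ u$ for some $\alpha<\mu$ and $u\in X^{<\mu}$. Now $f_\alpha\in Y$ and $u\in\bQ\subseteq Y[G*H]$. So the model is closed under sequences of length less than $\mu$, and a well-ordering of it solves the instance.
\end{proof}

We restore Choice by an iteration of the kind used in \cite[Theorem 226]{Woodin} and \cite[Part 1]{BLS2}. After $\bK$, force with the full support class iteration $\bH$ whose stage $\alpha$ is $\Col(\mu_\alpha,V_{\lambda_\alpha})$. Here $\mu_\alpha$ is the least regular cardinal of the current extension above $\omega_1$ and all earlier $\mu_\beta$. The ordinal $\lambda_\alpha$ is chosen in $N$. It is the least good ordinal above the earlier ones that satisfies the requirements of Lemma~\ref{lem:DC} for $\bK*\dot\bH_\alpha$ and every possible value of $\mu_\alpha$.

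Coordinatewise unions provide canonical lower bounds, so the tail from stage $\alpha$ is $\mu_\alpha$-directed closed. Recall the following facts of $\ZF$:
\begin{itemize}
\item under $\DC_\nu$, a $\nu^+$-closed forcing adds no $\nu$-sequences and preserves $\DC_\nu$;
\item $\DC_\nu$ implies that $\nu^+$ is regular;
\item $\DC_{<\nu}$ implies $\DC_\nu$ when $\nu$ is singular.
\end{itemize}
With Lemmas~\ref{lem:K} and~\ref{lem:DC}, they show by induction that $\DC_{<\mu_\alpha}$ holds at stage $\alpha$.

Let $K*H$ be generic, and put $W=N[K][H]$. Every set in $W$ is, from some stage $\alpha$ on, well-orderable of size less than $\mu_\alpha$. At that stage, $\DC_{<\mu_\alpha}$, Collection and the closure of the tail let us meet any definable family of dense open classes indexed by that set. In particular, the tail adds no subsets of it. As in Easton's theorem, this gives Replacement, Power Set and Choice, so $W\models\ZFC$. Moreover, $W$ has no new $\omega$-sequences from $N$ and no new $\omega_1$-sequences from $N[K]$. Hence it satisfies $\mathsf{CH}$.

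\begin{theorem}\label{thm:rc}
$\bK*\dot\bH$ forces $\rc$.
\end{theorem}
\begin{proof}
Suppose $p_0$ forces that $\dot T$ is a non-special tree of height $\omega_1$ on an ordinal $\rho$. By strengthening $p_0$, we may assume that $p_0\in\bP=\bK*\dot\bH_\eta$ and that $\dot T$ is a $\bP$-name, for some $\eta$. It suffices to find an extension of $p_0$ forcing that $\dot T$ has a non-special subtree of size $\aleph_1$. We follow the absorption and master condition argument of \cite{Tod83,EM}, with Lemma~\ref{lem:reflect} replacing the large cardinal embedding.

The poset $\bP$ is $\sigma$-closed. Let $p_1=(r_1,\dot q_1)\leq p_0$ and $a$ be given by Lemma~\ref{lem:reflect}. Choose $Y$ and $\alpha=Y\cap\kappa$ as in Lemma~\ref{lem:K}, with $a\in Y$ and $\theta$ large. Let $K\subseteq\bK$ be generic with $r_1\in K$.

Let $\bar\bH$ consist of the names in $Y$ for conditions of $\bH_\eta$, preordered by their interpretations under $K$. This preorder is decided by $K\cap Y=K\rest\alpha$. So it belongs to $N[K\rest\alpha]$, where it has size at most $\aleph_1$. It is $\sigma$-closed because $Y[K]$ is elementary and countably closed.

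By Lemma~\ref{lem:mcaloon}, over $N[K\rest\alpha]$ the $\alpha$-th coordinate of $K$ can be rearranged as a generic for the product of $\bar\bH$ below $\dot q_1$ with $\Col(\omega_1,\omega_1)$. Let $\bar H\in N[K]$ be the resulting filter on $\bar\bH$. Then
\[
\bar G=\{(r,\dot q)\in\bP\cap Y:r\in K\text{ and }\dot q\in\bar H\}
\]
is $N$-generic for $\bP\cap Y$ and contains $p_1$. By Lemma~\ref{lem:reflect}, $T_{\bar G}$ is non-special in $N[\bar G]=N[K\rest\alpha][\bar H]$. It has size $\aleph_1$ there.

For $\alpha<\beta<\kappa$, the model $N[K\rest\beta]$ is an extension of $N[\bar G]$ by a well-orderable $\sigma$-closed forcing. By Lemma~\ref{lem:tod}(2), $T_{\bar G}$ is non-special in each of these models. By Lemma~\ref{lem:K}, it is therefore non-special in $N[K]$.

In $N[K]$, the set $\{\dot q^K:\dot q\in\bar H\}$ is directed and has size at most $\aleph_1$. Let $m\in\bH_\eta$ be a lower bound, and let $H\subseteq\bH$ be generic with $m\in H$. Then $\bar G\subseteq K*H$, so $T_{\bar G}$ is a subtree of the interpretation of $\dot T$. It remains non-special because $H$ adds no subsets of $\omega_1$. Since $p_0\in K*H$, some extension of $p_0$ forces the required conclusion.
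\end{proof}

\begin{proof}[Proof of the Main Theorem]
The first assertion follows from Theorem~\ref{thm:rc} and the properties of $W$ established above. Since $N$ is a set, we have shown that $\NM$ proves the consistency of $\ZFC+\rc$. By Sargsyan's theorem, $\NM$ is consistent relative to a Woodin limit of Woodin cardinals. This gives the upper bound, and G\"odel's second incompleteness theorem makes it strict.
\end{proof}

Our argument is specific to trees of height $\omega_1$, since Step 3 of Lemma~\ref{lem:reflect} treats all the colors along one $\omega$-sequence. It leaves the following open.

\begin{question}
Is Rado's Conjecture at all regular uncountable cardinals, as in \cite{EM}, consistent relative to a Woodin limit of Woodin cardinals?
\end{question}

\end{document}
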